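# Almost all quadratic twists of a curve of genus at least two have only trivial rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a separable polynomial of degree at least 5 over a number field. We prove unconditionally that 100% of the curves $dy^2=f(x)$ have no rational points other than Weierstrass points. This remains true among the everywhere locally soluble twists, and for every curve of genus at least 2 with an involution. We deduce that a curve of genus at least 3 gains no points over 100% of quadratic fields. We also prove the corresponding conjecture of Khawaja and Siksek over $\mathbb Q$ in degree 3 for genus at least 4, and in degrees 4 and 5 for large genus.

## 1. Introduction

Evink, van der Heiden and Top [EHT] use 2-descent to show that many prime twists $C_p\colon y^2=x(x^2-p^2)(x^2-4p^2)$ have only their six obvious rational points. They ask whether this holds for all $p>5$. Behind this lies a general question: how often does a twist of a fixed curve have a non-obvious point?

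Curves are smooth, projective and geometrically integral. Let $C$ be a curve of genus $g\ge2$ over a number field $k$, with an involution $\iota$ defined over $k$. Put $B=C/\iota$, and let $\Omega\subset B(\bar k)$ be the branch set. For $d\in k^*/k^{*2}$ let $C^d$ be the corresponding twist. Let $\|d\|$ be the norm of the discriminant of $k(\sqrt d)/k$; there are $\asymp X$ classes with $\|d\|\le X$.

A point of $C^d$ is *trivial* if $\iota$ fixes it. Let $\nu(d)$ be the number of nontrivial points of $C^d(k)$. If $\Omega$ is empty, then $g(B)\ge 2$, and Faltings' theorem gives $\nu(d)=0$ for all but finitely many $d$. So we assume $\Omega\ne\emptyset$.

For a nonempty finite Galois set $I$, let $\alpha(I)\in(0,1]$ be the proportion of Galois elements that fix a point of $I$. Put $\alpha=\alpha(\Omega)$.

### Previous results

* For hyperelliptic curves over $\mathbb Q$, Granville [Gr] conjectured that about $X^{1/(g+1)}$ twists have $\nu(d)>0$. Assuming $abc$, he proved the bound $X^{1/(g-1)+o(1)}$, which is trivial for $g=2$.
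* If $\alpha<1$, almost all twists have no points for local reasons. This says nothing about the locally soluble twists. It also says nothing when $\alpha=1$, as happens when $\deg f$ is odd.
* For $f\in\mathbb Q[x]$ of degree $2g+1$ with Galois group $S_{2g+1}$, Smith [Sm, Theorem 3.8] proved that 100% of twists have at most three rational points. He obtains exactly one point when the 2-Selmer rank is even.
* Clark [Cl] found infinitely many twists violating the Hasse principle under hypotheses that include finiteness of $B(\mathbb Q)$. For general hyperelliptic curves, the results of Clark–Watson [CW] and König–Legrand [KL] assume $abc$ and $g\ge3$.
* Khawaja and Siksek [KS, Conjecture 3] conjecture that, for each $n\ge2$, a curve of genus at least 2 has no new point over 100% of fields of degree $n$, ordered by discriminant. A point over $K$ is *new* if its field of definition is $K$. They, and Mocanu–Ţurcaş [MT], prove cases for covers of $\mathbb P^1$ and of elliptic curves. They assume that some Galois element fixes no point of the odd part of the discriminant divisor, which is again a local obstruction.

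### New results

**Theorem A.** *There is $\eta=\eta(C,\iota,k)>0$ such that, for every $m\ge1$,*
$$\sum_{\|d\|\le X}\nu(d)^m\ll_m X(\log X)^{\alpha-1-\eta}.$$
*If some twist is everywhere locally soluble, then $\asymp X(\log X)^{\alpha-1}$ twists with $\|d\|\le X$ are.*

*Hence 100% of all twists, and 100% of the everywhere locally soluble twists, have only trivial rational points. If $\iota$ has no $k$-rational fixed point, then 100% of the everywhere locally soluble twists violate the Hasse principle.*

A field extension is *primitive* if it has no proper intermediate field. Write $J$ for the Jacobian of $C$.

**Theorem B.** *Let $C/k$ be any curve of genus $g\ge2$.*

1. *If $g\ge3$, or if $J(k)$ is not Zariski dense in $J$, then $C(K)=C(k)$ for 100% of quadratic extensions $K/k$.*
2. *Let $k=\mathbb Q$. Then $C$ has no new point over 100% of fields of degree $n$ in each of these cases: $n=3$ and $g\ge4$; $n=3$ and $J(\mathbb Q)$ finite; $n=4$ and $g>49$; $n=5$ and $g>81$.*
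3. *Let $k=\mathbb Q$, $n\ge2$ and $g>(2n-1)^2$. The discriminants of the primitive fields of degree $n$ over which $C$ has a new point have density zero in $\mathbb Z$.*

**Theorem C.** *Suppose that $B=\mathbb P^1$ and that all points of $\Omega$ are $k$-rational. Then*
$$\sum_{\|d\|\le X}\nu(d)\ll X^{5/(2g+2)}(\log X)^{O(1)}.$$
*If $k=\mathbb Q$, only finitely many squarefree $d$ with at most $2g-3$ prime factors have $\nu(d)>0$. In particular, $\#C_p(\mathbb Q)=6$ for all but finitely many primes $p$.*

We do not obtain a power saving for general $C$. The finiteness in Theorem C is ineffective, so it does not decide whether $p=5$ is the last exception in [EHT].

### Method

We use two-cover descent on the curve [BS], as [EHT, §6] does for $p=241$. At a split prime dividing $d$, a hyperelliptic curve meets only $2g+2$ of the $2^{2g}$ local descent classes of its Jacobian. We turn this into a saving by a Galois-equivariant form of the method of linked variables of Heath-Brown [HB] and Fouvry–Klüners [FK].

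Some degenerate descent classes survive. For most of these, the point lifts to a curve of genus at least 2 that depends on only part of $d$. The uniform Mordell theorem then applies.

## 2. Preliminaries

Let $S$ be a sufficiently large finite set of rational primes containing 2, and put $R=\mathcal O_k[1/S]$. We write $|\mathfrak d|$ for the absolute norm of an ideal and $\omega(\mathfrak d)$ for its number of prime factors. The letter $c$ denotes constants that may change from line to line.

### Quoted results

**(U)** [DGH, Theorem 1.1] A curve $H$ of genus at least 2 over a number field $F$ has at most $c^{1+\operatorname{rank}\operatorname{Jac}(H)(F)}$ rational points. Here $c$ depends only on the genus and $[F:\mathbb Q]$.

**(M)** [Sm, Theorem 1.1] For an abelian variety $J/k$ and fixed $m>0$,
$$\sum_{\|d\|\le X}\exp\big(m\operatorname{rank}J(k(\sqrt d))\big)\ll X.$$

**(A1)** [HT, Theorem 01] Let $h$ be a multiplicative function supported on squarefree ideals of $R$, with $0\le h(\mathfrak p)\le c$. For $Y\ge1$,
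$$\sum_{|\mathfrak d|\le Y}h(\mathfrak d)\ll_{c,k}\frac{Y}{\log 2Y}\exp\Big(\sum_{|\mathfrak p|\le Y}\frac{h(\mathfrak p)}{|\mathfrak p|}\Big).$$
Suppose also that $h(\mathfrak p)\le t(\mathrm{Frob}_{\mathfrak p})$ for $|\mathfrak p|>(\log X)^A$, where $t\ge0$ is a class function of mean $\bar t$ on a fixed finite Galois group. By Chebotarev's theorem, the sum up to $X$ is then at most $X(\log X)^{\bar t-1+o(1)}$.

**(A2)** [La] For a fixed number field there is $\kappa>0$ such that every nonprincipal ray class character $\psi$, to a modulus of norm $q$, satisfies $\sum_{|\mathfrak t|\le Y}\psi(\mathfrak t)\ll qY^{1-\kappa}$.

Partial summation gives $L(s,\psi)\ll\log 3q$ for $1<s\le2$. Taking $s=1+1/\log X$, we get for real $\psi$
$$\sum_{|\mathfrak P|\le X}\frac{\psi(\mathfrak P)}{|\mathfrak P|}\le\log\log 3q+O(1).\tag{1}$$

### The ideals $\mathfrak d_I(b)$

Let $B/k$ be any curve and $I\subset B(\bar k)$ a finite Galois-stable set. Take $S$ so large that $B$ has a smooth proper model over $R$ in which the closure of $I$ is étale. For $b\in B(k)\setminus I$, let $\mathfrak d_I(b)$ be the product of the primes of $R$ at which $b$ meets this closure with odd multiplicity. For $S$ large enough we have:

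* **(D1)** $\mathfrak d_{I\sqcup I'}(b)=\mathfrak d_I(b)\mathfrak d_{I'}(b)$. If $\mathfrak p\mid\mathfrak d_I(b)$, then $\mathrm{Frob}_{\mathfrak p}$ fixes a point of $I$.
* **(D2)** If $\phi\colon B'\to B$ is finite and unramified over $I$, then $\mathfrak d_{\phi^{-1}I}(b')=\mathfrak d_I(\phi(b'))$.
* **(D3)** If $b\in (C/\iota)(k)$ lies under a nontrivial point of $C^d(k)$, then $\mathfrak d_\Omega(b)$ is the product of the primes of $R$ at which $d$ has odd valuation.

For (D3), note that the cover is locally $y^2=t$, with $t$ a local equation of the branch divisor.

Let $V_I(X)$ be the number of ideals of norm at most $X$ of the form $\mathfrak d_I(b)$. An upper bound for $V_I$ proved after enlarging $S$ implies the same bound, up to a constant, for the original $S$. Each ideal in (D3) arises from $O(1)$ classes $d$, so
$$\#\{d:\|d\|\le X,\ \nu(d)>0\}\ll V_\Omega(X).\tag{2}$$

**Lemma 1.** *Suppose that $g(B)=0$ and $|I|\ge5$, or that $g(B)=1$ and $I\neq\emptyset$. For each $\mathfrak d$, at most $c^{1+\omega(\mathfrak d)}$ points $b$ have $\mathfrak d_I(b)=\mathfrak d$. Hence*
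$$\#\{b:|\mathfrak d_I(b)|\le Y\}\ll Y(\log 2Y)^c.$$

*Proof.* We may assume $B(k)\ne\emptyset$. In genus one, $B(k)$ is covered by the images of finitely many maps $P\mapsto 2P+P_0$. By (D2) we may therefore assume $|I|\ge2$.

Fix $\theta_0\in I$. Over a finite extension $L/k$, choose functions $\phi_\theta$, for $\theta\in I\setminus\{\theta_0\}$, with divisors of the form $\theta-\theta_0+2D_\theta$. Adjoining their square roots gives a geometrically connected cover $H\to B_L$ with group $\Gamma=(\mathbb Z/2)^{|I|-1}$. It has ramification index 2 over $I$ and is unramified elsewhere. Thus
$$2g(H)-2=|\Gamma|\,\big(2g(B)-2+|I|/2\big)>0.$$
Enlarge $L$ so that $\operatorname{Jac}(H)[2]$ is rational.

Let $\Sigma$ consist of the places of $L$ dividing $\mathfrak d$, together with a sufficiently large fixed finite set. Let $G_\Sigma$ be the Galois group of the maximal extension of $L$ unramified outside $\Sigma$. Then $\dim H^1(G_\Sigma,\mathbb F_2)\ll1+\omega(\mathfrak d)$.

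Discard the finitely many zeros and poles of the $\phi_\theta$. If $\mathfrak d_I(b)=\mathfrak d$, each $\phi_\theta(b)$ has even valuation outside $\Sigma$. So $b$ lifts to an $L$-point of a twist $H^\rho$ with $\rho\in\operatorname{Hom}(G_\Sigma,\Gamma)$. There are at most $c^{1+\omega(\mathfrak d)}$ such twists.

The Jacobian of $H^\rho$ has good reduction outside $\Sigma$, and Galois acts on its 2-torsion through the 2-group $\Gamma$. That module therefore has a filtration with quotients $\mathbb F_2$. Hence
$$\operatorname{rank}\operatorname{Jac}(H^\rho)(L)\le\dim H^1\big(G_\Sigma,\operatorname{Jac}(H^\rho)[2]\big)\ll1+\omega(\mathfrak d).$$
Now apply (U), and then (A1). ∎

**Proof of Theorem C.** Here $\mathfrak d_\Omega(b)=\prod_{\theta\in\Omega}\mathfrak d_{\{\theta\}}(b)$. If this has norm at most $X$, the product of the five smallest factors has norm at most $X^{5/(2g+2)}$. Apply Lemma 1 to each five-element subset of $\Omega$.

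If $d$ has at most $2g-3$ prime factors, then five of the $2g+2$ factors equal $(1)$. Lemma 1 leaves finitely many $b$, and $b$ determines $d$. Finally, $C_p$ is isomorphic to $py^2=x(x^2-1)(x^2-4)$. ∎

## 3. Quotients of genus one

**Proposition 2.** *If $g(B)=1$ and $I\ne\emptyset$, then $V_I(X)\ll X(\log X)^{\alpha(I)-1-\eta}$ for some $\eta>0$.*

*Proof.* We may assume that $B$ is an elliptic curve. Fix a prime $\ell>|I|$. The images of finitely many maps $\phi(P)=\ell P+P_0$ cover $B(k)$. By (D2), it suffices to bound $V_{I'}(X)$ for $I'=\phi^{-1}(I)$.

Suppose that $I'=I_1\sqcup I_2$ with both parts nonempty and Galois-stable. If $|\mathfrak d_{I'}(b)|\le X$, then some $\mathfrak d_{I_j}(b)$ has norm at most $X^{1/2}$. Lemma 1 gives $V_{I'}(X)\ll X^{1/2}(\log X)^c$.

Otherwise the Galois group of $k(I')/k$ is transitive on $I'$, a set of size $\ell^2|I|$. Every orbit of a Sylow $\ell$-subgroup $Q$ on $I'$ then has size divisible by $\ell^2$. Since $\ell>|I|$, the group $Q$ fixes $I$ pointwise. So $Q$ is transitive on each fibre of $I'\to I$.

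The elements of $Q$ with a fixed point in a given fibre lie in the conjugates of one proper subgroup. They therefore lie in one normal subgroup of index $\ell$. Fewer than $\ell$ such subgroups cannot cover $Q$. So some element fixes $I$ pointwise and has no fixed point in $I'$.

Thus $\alpha(I')<\alpha(I)$. By (D1) and (A1), $V_{I'}(X)\le X(\log X)^{\alpha(I')-1+o(1)}$. ∎

## 4. Quotients of genus zero: the character sum

In this section and the next, $B=\mathbb P^1$, so $|\Omega|=2g+2\ge6$. Choose the coordinate so that $\infty\notin\Omega$. Put $L=k(\Omega)$ and $G=\operatorname{Gal}(L/k)$. Enlarge $S$ so that:

* $L/k$ is unramified outside $S$;
* the elements of $\Omega$ are $S$-integers whose differences are $S$-units;
* the ring of $S$-integers of every intermediate field is principal.

For each prime $\mathfrak p$ of $R$, fix a prime $\mathfrak P$ of $L$ above it, with Frobenius $\sigma_{\mathfrak p}\in G$. Write $\operatorname{fix}_\Lambda(\sigma)$ and $\operatorname{cyc}_\Lambda(\sigma)$ for the numbers of fixed points and of cycles of $\sigma$ on a finite $G$-set $\Lambda$. Fixed points count as cycles.

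### 4.1. Markings

For a finite $G$-set $\Lambda$, let $R_\Lambda$ be the ring of equivariant maps $\Lambda\to\mathcal O_L[1/S]$. It is a product of rings of $S$-integers of intermediate fields, one for each orbit. Its primes above $\mathfrak p$ are the ideals $\{a:a(\lambda)\in\mathfrak P\}$. They correspond to the cycles of $\sigma_{\mathfrak p}$, and the residue degree is the length of the cycle.

A *$\Lambda$-marking* is an ideal $\mathfrak r$ of $R_\Lambda$ whose relative norm $\mathrm N\mathfrak r\subset R$ is squarefree. Equivalently, it is a squarefree ideal of $R$ together with a *mark* $\lambda_{\mathfrak p}\in\Lambda$, fixed by $\sigma_{\mathfrak p}$, at each of its primes. We write $(a/\mathfrak r)$ for the quadratic residue symbol.

Choose a generator $\gamma(\mathfrak q)$ of each prime of $R_\Omega$, and extend $\gamma$ multiplicatively.

Let $b=(u:v)\notin\Omega$ with $u,v\in R$ coprime. Define $\xi\in R_\Omega$ by $\xi(\theta)=u-\theta v$. For each $\mathfrak p$, at most one $\xi(\theta)$ lies in $\mathfrak P$. If one does, then $\sigma_{\mathfrak p}\theta=\theta$ and $v\notin\mathfrak p$. Therefore
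$$\xi=\varepsilon\,\gamma(\mathfrak a)\,y^2,\tag{3}$$
where $\mathfrak a=\mathfrak a(b)$ is an $\Omega$-marking of norm $\mathfrak d_\Omega(b)$, $y\in R_\Omega$, and $\varepsilon$ lies in a fixed finite set of units. We treat each $\varepsilon$ separately.

From now on,
$$\Lambda=\{(\theta,T):\theta\in\Omega,\ T\subset\Omega\setminus\{\theta\},\ |T|\text{ even}\}.$$
Define a multiplicative map $\Psi\colon R_\Omega\to R_\Lambda$ and a unit $\mu\in R_\Lambda$ by
$$(\Psi a)(\theta,T)=\prod_{\theta'\in T}a(\theta'),\qquad \mu(\theta,T)=\prod_{\theta'\in T}(\theta-\theta')\,\varepsilon(\theta').$$

Let $\mathfrak a$ be an $\Omega$-marking with mark $\theta$ at $\mathfrak p$, and let $(\theta,T)\in\Lambda$ be fixed by $\sigma_{\mathfrak p}$. Then $(\mu\,\Psi\gamma(\mathfrak a))(\theta,T)$ reduces modulo $\mathfrak P$ to an element of $\mathbb F_{\mathfrak p}^*$. Call $\mathfrak a$ *admissible* if this element is a square in $\mathbb F_{\mathfrak p}^*$ for all such $\mathfrak p$ and $T$.

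The marking $\mathfrak a(b)$ is admissible. Indeed, $\xi(\theta')\equiv(\theta-\theta')v \pmod{\mathfrak P}$, so (3) gives
$$\big(\mu\,\Psi\gamma(\mathfrak a)\,(\Psi y)^2\big)(\theta,T)\equiv\Big(v^{|T|/2}\prod_{\theta'\in T}(\theta-\theta')\Big)^2 \pmod{\mathfrak P},$$
and both quantities being squared are fixed by $\sigma_{\mathfrak p}$.

Since $|\Omega|-1$ is odd, $\sigma_{\mathfrak p}$ has a cycle of odd length on $\Omega\setminus\{\theta\}$. So the $\sigma_{\mathfrak p}$-stable even sets $T\subset\Omega\setminus\{\theta\}$ form a group of order $2^{\operatorname{cyc}_\Omega(\sigma_{\mathfrak p})-2}$ under symmetric difference. The residue symbol above is a character of this group.

For a $\Lambda$-marking $\mathfrak r$, let $\bar{\mathfrak r}$ be the $\Omega$-marking obtained by forgetting the sets $T$. Orthogonality gives
$$1_{\mathfrak a\text{ admissible}}=w(\mathrm N\mathfrak a)\sum_{\bar{\mathfrak r}=\mathfrak a}\chi(\mathfrak r),\qquad \chi(\mathfrak r)=\Big(\frac{\mu\,\Psi\gamma(\bar{\mathfrak r})}{\mathfrak r}\Big).\tag{4}$$
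Here $w$ is multiplicative, with $w(\mathfrak p)=2^{2-\operatorname{cyc}_\Omega(\sigma_{\mathfrak p})}$. Note that $w(\mathfrak p)\le1$ whenever $\mathfrak p$ can carry a mark.

For $\Lambda$-markings with coprime relative norms,
$$\chi(\mathfrak r\mathfrak s)=\chi(\mathfrak r)\chi(\mathfrak s)\{\mathfrak r,\mathfrak s\},\qquad \{\mathfrak r,\mathfrak s\}=\Big(\frac{\Psi\gamma(\bar{\mathfrak r})}{\mathfrak s}\Big)\Big(\frac{\Psi\gamma(\bar{\mathfrak s})}{\mathfrak r}\Big).\tag{5}$$
The bracket is symmetric and bimultiplicative. Set it equal to 0 when the relative norms are not coprime.

### 4.2. A bilinear estimate

Call $(\theta,T)$ and $(\theta',T')$ *linked* if exactly one of $\theta\in T'$ and $\theta'\in T$ holds. Call two $G$-orbits $O,O'\subset\Lambda$, possibly equal, *linked* if some element of $O$ is linked to some element of $O'$. In that case every element of $O$ is linked to some element of $O'$.

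**Lemma 3.** *There are $\delta,c>0$ with the following property. Let $O,O'$ be linked, $1\le M\le N$, and $|x_{\mathfrak r}|,|y_{\mathfrak s}|\le1$. Then*
$$Z=\sum_{|\mathfrak r|\le M}\ \sum_{|\mathfrak s|\le N}x_{\mathfrak r}y_{\mathfrak s}\{\mathfrak r,\mathfrak s\}\ll M^{1-\delta}N(\log 2N)^c,$$
*where $\mathfrak r$ runs over $O$-markings and $\mathfrak s$ over $O'$-markings.*

*Proof.* Let $\mathfrak r$ have marks $(\theta_{\mathfrak p},T_{\mathfrak p})$. Let $\mathfrak r^\dagger$ be the product, over $\mathfrak p\mid\mathrm N\mathfrak r$, of the primes of $R_\Omega$ corresponding to the cycles of $\sigma_{\mathfrak p}$ in $T_{\mathfrak p}$. An element of a finite field is a square exactly when its norm to a subfield is. Hence $(\Psi a/\mathfrak r)=(a/\mathfrak r^\dagger)$.

Quadratic reciprocity in the factors of $R_\Omega$ gives
$$\Big(\frac{\gamma(\bar{\mathfrak s})}{\mathfrak r^\dagger}\Big)=\pm\Big(\frac{\gamma(\mathfrak r^\dagger)}{\bar{\mathfrak s}}\Big).$$
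The sign is a product of Hilbert symbols at the places over $S$ and $\infty$. It depends only on the square classes of $\gamma(\mathfrak r^\dagger)$ and $\gamma(\bar{\mathfrak s})$ at those places. After dividing each variable into $O(1)$ classes, we may therefore replace $\{\mathfrak r,\mathfrak s\}$ by $\psi_{\mathfrak r}(\mathfrak s)=(\Phi_{\mathfrak r}/\mathfrak s)$, where $\Phi_{\mathfrak r}\in R_{O'}$ is
$$\Phi_{\mathfrak r}(\theta,T)=\gamma(\mathfrak r^\dagger)(\theta)\prod_{\theta'\in T}\gamma(\bar{\mathfrak r})(\theta').$$

Let $K$ be the fraction field of $R_{O'}$. Extend $\psi_{\mathfrak r}$ by the same formula to all ideals of $R_{O'}$ prime to $\mathrm N\mathfrak r$, and by zero to the others. It is the ray class character of $K(\sqrt{\Phi_{\mathfrak r}})/K$, to a modulus of norm $O(M^{|G|})$.

Let $\mathfrak p\mid\mathrm N\mathfrak r$, and choose $(\theta,T)\in O'$ linked to $(\theta_{\mathfrak p},T_{\mathfrak p})$. Then
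$$v_{\mathfrak P}\big(\Phi_{\mathfrak r}(\theta,T)\big)=1_{\theta\in T_{\mathfrak p}}+1_{\theta_{\mathfrak p}\in T}=1.$$
So $K(\sqrt{\Phi_{\mathfrak r}})/K$ ramifies at some prime above each $\mathfrak p\mid\mathrm N\mathfrak r$, and above no other prime of $R$. Thus $\psi_{\mathfrak r}\psi_{\mathfrak r'}$ is nonprincipal unless $\mathrm N\mathfrak r=\mathrm N\mathfrak r'$. By the divisor bound, this equality holds for $O(M^{3/2})$ pairs.

We now lengthen the inner sum, as in [FI, §21]. Fix an integer $r\ge(2|G|+1)/\kappa$, with $\kappa$ as in (A2) for $K$. There are $O(M)$ markings $\mathfrak r$, so Hölder's inequality gives
$$|Z|^r\ll M^{r-1}\sum_{|\mathfrak t|\le N^r}\tau_r(\mathfrak t)\Big|\sum_{\mathfrak r}x'_{\mathfrak r}\psi_{\mathfrak r}(\mathfrak t)\Big|$$
for some $|x'_{\mathfrak r}|=1$. Here $\tau_r$ is the $r$-fold divisor function on ideals of $R_{O'}$. By (A2),
$$\sum_{|\mathfrak t|\le N^r}\Big|\sum_{\mathfrak r}x'_{\mathfrak r}\psi_{\mathfrak r}(\mathfrak t)\Big|^2\ll M^{3/2}N^r+M^{2+2|G|}N^{r(1-\kappa)}\ll M^{3/2}N^r.$$
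Cauchy–Schwarz now gives $|Z|^r\ll M^{r-1/4}N^r(\log 2N)^{r^2/2}$. ∎

### 4.3. Counting admissible markings

Put $z=(\log X)^A$. For an $\Omega$-marking $\mathfrak a$, let $I(\mathfrak a)\subset\Omega$ be the union of the $G$-orbits of its marks at primes of norm greater than $z$.

For a $G$-stable set $I\subset\Omega$ and $\sigma\in G$, put $e=1$ if $\sigma$ has a cycle of odd length on $\Omega\setminus I$, and $e=2$ otherwise. Define
$$t_I(\sigma)=\operatorname{fix}_I(\sigma)\,2^{\,e-\operatorname{cyc}_I(\sigma)},\qquad \beta_I=\frac1{|G|}\sum_{\sigma\in G}t_I(\sigma).$$

**Proposition 4.** *Let $\epsilon>0$, and let $A$ be sufficiently large in terms of $\epsilon$. The number of admissible $\mathfrak a$ with $|\mathfrak a|\le X$ and $I(\mathfrak a)=I$ is $O\big(X(\log X)^{\beta_I-1+\epsilon}\big)$.*

*Proof.* Put $W(t)=\max(0,1-t)$. By (4), the number is at most
$$2\sum_{I(\bar{\mathfrak r})=I}W\big(|\mathfrak r|/2X\big)\,w(\mathrm N\mathfrak r)\,\chi(\mathfrak r).$$

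Fix an integer $m>2|\Lambda|/\epsilon$. Give each prime of $\mathfrak r$ one of $m$ colours, in all possible ways, and replace $w(\mathfrak p)$ by $w(\mathfrak p)/m$. This leaves the sum unchanged. Grouping the primes by colour and by the orbit of their mark, write $\mathfrak r=\prod_{O,j}\mathfrak r_{O,j}$. The factors are $O$-markings with pairwise coprime relative norms.

Let $\mathcal L$ be the set of indices $(O,j)$ for which $\mathfrak r_{O,j}$ has a prime factor of norm greater than $z$. The condition $I(\bar{\mathfrak r})=I$ says that the union of the orbits occurring in $\mathcal L$ has image $I$ in $\Omega$. We fix such an $\mathcal L$ and bound its contribution. Fixing $\mathcal L$ imposes a separate condition on each variable.

*Case 1: two distinct indices in $\mathcal L$ have linked orbits.* Call the two variables $\mathfrak s_1,\mathfrak s_2$. Fix the others, with product $\mathfrak t$, and put $Y=2X/|\mathfrak t|$. By (5), the summand has the form
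$$x_{\mathfrak s_1}y_{\mathfrak s_2}\{\mathfrak s_1,\mathfrak s_2\}\,W\big(|\mathfrak s_1||\mathfrak s_2|/Y\big),\qquad |x_{\mathfrak s_1}|,|y_{\mathfrak s_2}|\le1.$$
Cover the range by $O(\log^2X)$ disjoint boxes $M_i<|\mathfrak s_i|\le2M_i$, with $M_i\ge z$ and $M_1M_2\le Y$. Separate the variables using
$$W(t)=\frac1{2\pi i}\int_{\operatorname{Re}s=1}\frac{t^{-s}}{s(s+1)}\,ds.$$
On a box, $|t^{-s}|\le Y/(M_1M_2)$. By Lemma 3 and symmetry, each box contributes $O(Yz^{-\delta}(\log X)^c)$. Summing over the boxes and the other variables gives $O(Xz^{-\delta}(\log X)^{c'})$, with $c'$ independent of $A$. For large $A$ this is $O(X/\log X)$.

*Case 2: no two distinct indices in $\mathcal L$ have linked orbits.* An orbit linked to itself then occurs in $\mathcal L$ with at most one colour. Let $U$ be the union of the orbits occurring in $\mathcal L$ that are not linked to themselves.

Using $|\chi|\le1$, we bound the contribution by $2\sum_{|\mathfrak d|\le2X}h(\mathfrak d)$. Here $h$ is multiplicative and supported on squarefree ideals, $h(\mathfrak p)=|\Lambda|$ for $|\mathfrak p|\le z$, and
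$$h(\mathfrak p)=w(\mathfrak p)\operatorname{fix}_U(\sigma_{\mathfrak p})+|\Lambda|/m\qquad\text{for }|\mathfrak p|>z.$$
By (A1), it suffices to prove
$$2^{2-\operatorname{cyc}_\Omega(\sigma)}\operatorname{fix}_U(\sigma)\le t_I(\sigma).\tag{6}$$

For each $\theta'\in I$ choose an element $(\theta',T_{\theta'})$ of an orbit occurring in $\mathcal L$. An element $(\theta,T)\in U$ is linked to none of these. Therefore
$$T\cap I=\{\theta'\in I:\theta\in T_{\theta'}\},$$
which depends only on $\theta$.

If $\sigma$ fixes $(\theta,T)$, there are at most $\operatorname{fix}_I(\sigma)$ choices for $\theta$. The set $T\setminus I$ is then a union of cycles whose total length has prescribed parity. There are at most $2^{\operatorname{cyc}_{\Omega\setminus I}(\sigma)+e-2}$ such sets. This proves (6). ∎

**Lemma 5.** *If $|I|\ge3$, then $\beta_I\le\alpha-1/(4|G|)$.*

*Proof.* Put $j=\operatorname{fix}_I(\sigma)$. We first show $t_I(\sigma)\le1$.

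If $e=1$, then $t_I(\sigma)\le j2^{1-j}\le1$. The same holds if $\sigma$ moves a point of $I$, because then $\operatorname{cyc}_I(\sigma)\ge j+1$. In the remaining case $e=2$ and $j=|I|$. Then $|I|$ is even, so $j\ge4$ and $t_I(\sigma)=j2^{2-j}\le1$.

Also $t_I(\sigma)=0$ if $\sigma$ has no fixed point in $\Omega$. Finally, $t_I(1)=|I|2^{1-|I|}\le3/4$ if $I\ne\Omega$, and $t_\Omega(1)=|\Omega|2^{2-|\Omega|}\le3/8$. ∎

## 5. Quotients of genus zero: the degenerate classes

**Proposition 6.** *If $B=\mathbb P^1$, then $V_\Omega(X)\ll X(\log X)^{\alpha-1-\eta}$ for some $\eta>0$.*

*Proof.* Fix a large $A$, and sort the points $b$ with $|\mathfrak d_\Omega(b)|\le X$ by $I=I(\mathfrak a(b))$.

**(a) $|I|\ge3$.** Apply Proposition 4 with $\epsilon=1/(8|G|)$, and Lemma 5.

**(b) $I=\emptyset$.** All primes of $\mathfrak d_\Omega(b)$ have norm at most $z$. By (A1) there are at most $X(\log X)^{-1+o(1)}$ such ideals. This suffices because $\alpha>0$.

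**(c) $I$ contains an orbit $I_0$ with $|\Omega\setminus I_0|\ge5$.** Then $|\mathfrak d_{I_0}(b)|>z$, so $|\mathfrak d_{\Omega\setminus I_0}(b)|\le X/z$. For large $A$, Lemma 1 leaves $O(X/\log X)$ points.

**(d) The remaining case.** Now $|\Omega|=6$ and $I$ is a single orbit of size 2, so $\alpha\ge\alpha(I)=1/2$. Put $I^c=\Omega\setminus I$ and $\mathfrak e=\mathfrak d_{I^c}(b)$. All primes of $\mathfrak e$ have norm at most $z$.

By (A1), at most $X(\log X)^{-1/2+o(1)}$ ideals arise. This suffices if $\alpha>1/2$. So assume $\alpha=1/2$. In particular, $I^c$ contains no rational point.

Suppose first that $\mathfrak e=(1)$. Then $b$ lifts to a rational point on one of finitely many genus one curves $y^2=\varepsilon'\prod_{\theta\in I^c}(x-\theta)$, with $\varepsilon'\in R^*/R^{*2}$. These covers are unramified over $I$, and the preimage $I'$ of $I$ has $\alpha(I')\le1/2$. Proposition 2 and (D2) give the required bound.

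Now suppose that $\mathfrak e\ne(1)$. There are a prime $\mathfrak Q\mid\mathfrak e$ of $L$ and a point $\theta_1\in I^c$ with $v_{\mathfrak Q}(\xi(\theta_1))$ odd. Choose $\tau\in G$ with $\theta_2=\tau\theta_1\ne\theta_1$, and choose a third point $\theta_3\in I^c$. For $\theta\in I$ and $j=1,2$, put
$$a_{\theta,j}=\xi(\theta_j)\,\xi(\theta_3)\,(\theta-\theta_j)(\theta-\theta_3)\in L^*.$$
The valuations at $\mathfrak Q$ and $\tau\mathfrak Q$ show that $a_{\theta,1}$ and $a_{\theta,2}$ are independent modulo squares. All four elements have even valuation away from $S$ and $\mathfrak e$. So, given $\mathfrak e$, there are at most $c^{1+\omega(\mathfrak e)}$ possibilities for their square classes.

Fix $\mathfrak e$ and these classes. Let $\psi_{\theta,j}$ be the corresponding quadratic characters of $L$. Their moduli have norm $O(|\mathfrak e|^{|G|})$.

Let $\mathfrak P$ be any prime of $L$ dividing $\mathfrak d_I(b)$. Then $u\equiv\theta v\pmod{\mathfrak P}$ for some $\theta\in I$, and both $a_{\theta,j}$ are nonzero squares modulo $\mathfrak P$. Hence
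$$\frac14\sum_{\theta\in I}\big(1+\psi_{\theta,1}(\mathfrak P)\big)\big(1+\psi_{\theta,2}(\mathfrak P)\big)\ge1.$$
The left side is nonnegative at every prime. By (1), the sum of $1/|\mathfrak P|$ over the primes of norm at most $X$ satisfying this inequality is at most
$$\tfrac12\log\log X+\tfrac32\log\log3|\mathfrak e|+O(1).$$

Every prime of $\mathfrak d_I(b)$ splits in the quadratic extension $k(I)$. Such primes have density $1/2$. Those that split completely in $L$ have density $1/|G|$, and each has $|G|$ primes above it. So the primes of norm at most $X$ that can divide $\mathfrak d_I(b)$ satisfy
$$\sum\frac1{|\mathfrak p|}\le\Big(\frac12-\frac1{2|G|}\Big)\log\log X+\frac32\log\log3|\mathfrak e|+O(1).$$

Apply (A1) with $Y=X/|\mathfrak e|$, and use $\log X\ll\log(2Y)\log(3|\mathfrak e|)$. Given $\mathfrak e$, the number of possible $\mathfrak d_I(b)$ is
$$\ll\frac{c^{\omega(\mathfrak e)}(\log3|\mathfrak e|)^3}{|\mathfrak e|}\,X(\log X)^{-1/2-1/(2|G|)}.$$
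Since $\log3|\mathfrak e|\le2^{\omega(\mathfrak e)}\log z$, the first factor sums over $\mathfrak e$ to $(\log z)^{O(1)}=(\log X)^{o(1)}$. ∎

*Example.* Let $f$ have degree $2g+1$ and Galois group $S_{2g+1}$. Cases (b) and (c) leave only $I=\{\text{roots of }f\}$, for which $\beta_I=\binom{4g}{2g}2^{-4g}$. For an $S_5$ quintic, therefore, at most $X(\log X)^{-93/128+o(1)}$ twists have an affine rational point.

## 6. Proof of Theorem A

If $B(k)$ is finite, then $V_\Omega$ is bounded. Otherwise $B$ is $\mathbb P^1$ or an elliptic curve. In all cases, (2) and Propositions 2 and 6 give $\eta_0>0$ with
$$\#\{d:\|d\|\le X,\ \nu(d)>0\}\ll X(\log X)^{\alpha-1-\eta_0}.$$

We have $\nu(d)\le\#C(k(\sqrt d))$. So (U) and (M) give $\sum_{\|d\|\le X}\nu(d)^{mq}\ll X$ for all fixed $m$ and $q$. By Hölder's inequality,
$$\sum_{\|d\|\le X}\nu(d)^m\ll X(\log X)^{(\alpha-1-\eta_0)(1-1/q)}.$$
Taking $q$ large proves the first assertion with $\eta=\eta_0/2$.

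It remains to count the locally soluble twists. Let $C^{d_0}$ be one of them. Enlarge $S$ so that $d_0$ is a unit of $R$, $(C,\iota)$ has good reduction over $R$, and every genus $g$ curve over each $\mathbb F_{\mathfrak p}$ has a point. The last condition can be arranged by Weil's bound. Let $\mathcal P$ be the set of primes of $R$ whose Frobenius fixes a point of $\Omega$.

If $v_{\mathfrak p}(d)$ is even, then $C^d$ has good reduction at $\mathfrak p$, so $C^d(k_{\mathfrak p})\ne\emptyset$. If $\mathfrak p\in\mathcal P$, every twist has a trivial $k_{\mathfrak p}$-point. If $v_{\mathfrak p}(d)$ is odd and $\mathfrak p\notin\mathcal P$, the local forms of (D1) and (D3) show that $C^d(k_{\mathfrak p})=\emptyset$.

By the theorems of Chebotarev and Wirsing [Wi], there are $\asymp X(\log X)^{\alpha-1}$ squarefree ideals of norm at most $X$ supported on $\mathcal P$. This gives the upper bound.

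For the lower bound, choose a modulus $\mathfrak m$ supported over $S$ and $\infty$ such that elements congruent to 1 modulo $\mathfrak m$ are squares at all those places. In each ray class containing a squarefree ideal supported on $\mathcal P$, fix one such ideal $\mathfrak d_0$. For any such ideal $\mathfrak d$ in that class, write $\mathfrak d\mathfrak d_0^{-1}=(a)$ with $a\equiv1\pmod{\mathfrak m}$. Then $C^{d_0a}$ is everywhere locally soluble, and $\|d_0a\|\ll|\mathfrak d|$. Each square class arises from $O(1)$ ideals $\mathfrak d$. ∎

## 7. New points over fields of small degree

### 7.1. Fibres of an arbitrary cover

**Proposition 7.** *Let $\phi\colon Y\to B$ be a morphism of degree $n\ge2$ between curves over $\mathbb Q$, with $g(Y)\ge2$. For $b\in B(\mathbb Q)$ outside the branch set, let $\Delta_b$ be the discriminant of the étale algebra $\phi^{-1}(b)$. Fix $M$. Then only $o(X)$ points $b$ satisfy both $|\Delta_b|\le X$ and $p^2\nmid\Delta_b$ for all primes $p>M$.*

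*Proof.* We may assume that $B(\mathbb Q)$ is infinite. Let $D\to B$ be the double cover defined by the square root of the discriminant of $\phi$. If $D$ is a curve of genus at least 2, we are done by Theorem A with $m=1$, because $b$ lies under a nontrivial rational point of $D^{\Delta_b}$. We reduce to this case.

Let $s_\theta\in S_n$ be the local monodromy at a branch point $\theta$. For all but finitely many $p$, the following holds [Be, Co]. If $b$ meets $\theta$ above $p$ with multiplicity $i$, then inertia at $p$ acts on the fibre through a conjugate of $\langle s_\theta^i\rangle$.

The integers $i$ for which $s_\theta^i$ is the identity or a transposition form a subgroup $e_\theta\mathbb Z$, because a cyclic group has at most one involution. For tame $p$, the condition $p^2\nmid\Delta_b$ says that inertia is trivial or generated by a transposition. So, outside a fixed finite set of primes, our points $b$ meet each $\theta$ with multiplicity divisible by $e_\theta$.

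*First case.* Suppose that $B=\mathbb P^1$, and that either exactly one $e_\theta$ exceeds 1, or exactly two do and they are unequal. These points contribute at most $2n-3$ to the ramification degree $2g(Y)-2+2n\ge2n+2$. At every other branch point $s_\theta$ is a transposition, so there are at least five such points. Hence $g(D)\ge2$.

*Second case.* Otherwise, the Bundgaard–Nielsen–Fox theorem gives a connected Galois cover of $B_{\bar{\mathbb Q}}$ with ramification index exactly $e_\theta$ over each $\theta$, and no other ramification. We argue as in [DG].

Replace the corresponding subgroup of the orbifold fundamental group by a characteristic subgroup of finite index contained in it. The $e_\theta$ are Galois invariant. So a rational base point descends this cover to a cover $B'\to B$ over $\mathbb Q$ that is generically a torsor under a finite group scheme. Its fibres over our points $b$ are unramified outside a fixed finite set. By Hermite's theorem, these $b$ lift to rational points on finitely many twists of $B'$.

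Fix one twist and call it $B'$. By Faltings' theorem we may assume $g(B')\le1$. Pull $\phi$ back to $B'$ and normalize. All nontrivial local monodromies are now transpositions; let there be $r$ of them. A geometric component of the Galois closure dominates $Y$, so Riemann–Hurwitz gives
$$2g(B')-2+r/2>0.$$
In particular $r>0$. The discriminant double cover of $B'$ is branched at exactly these $r$ points, so it is a curve of genus at least 2. Apply the first paragraph to it. ∎

### 7.2. Proof of Theorem B

Let $\mathcal Z\subset\operatorname{Sym}^nC$ be the Zariski closure of the closed points of degree $n$ with primitive residue field.

**Step 1: $\dim\mathcal Z\le1$ in every case of the theorem.** We use Faltings' theorem [Fa]: an irreducible subvariety of an abelian variety with dense rational points is a translate of an abelian subvariety. Let $W_n$ be the image of $\operatorname{Sym}^nC$ in $\operatorname{Pic}^nC$.

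For $n=2$, the surface $\operatorname{Sym}^2C$ is birational to $W_2$, which generates $J$. Its rational points can be dense only if $g=2$ and $J(k)$ is dense.

For $n=3$, every linear system of degree 3 has dimension at most 1. This settles the case of finite $J(\mathbb Q)$. Now let $g\ge4$. A cubic point that moves in a pencil defines a base-point-free $g^1_3$, and $C$ has at most two of these. Any component of $\mathcal Z$ not contained in these pencils maps birationally onto a translate of an abelian subvariety inside $W_3$. By [DF], such a translate in $W_n$ has dimension at most $n/2$ when $n\le g-1$.

For $g>(2n-1)^2$ we use a theorem of Derickx, stated in [MT, Theorem 1.2]. If there are infinitely many primitive points of degree $n$, then all but finitely many are fibres of a single morphism of degree $n$ from $C$ to a curve.

**Step 2: reduction to fibres.** Let $B$ be the normalization of a one-dimensional component of $\mathcal Z$. It has infinitely many rational points, so it is geometrically integral. Let $Y\to B$ be the normalized pullback of the universal divisor. Infinitely many fibres are primitive fields of degree $n$, so $Y$ is integral.

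If the constant field of $Y$ were larger than $k$, primitivity would force all these fields to equal it. Then $C$ would have infinitely many points over one number field, which is impossible. So $Y$ is geometrically integral. It dominates $C$, so $g(Y)\ge2$.

Thus all but finitely many primitive points of degree $n$ come from rational fibres of finitely many such covers $Y\to B$.

**Step 3: counting.** Part 1 follows from Theorem A. Part 3 follows from Proposition 7, since the integers divisible by some $p^2$ with $p>M$ have upper density at most $1/M$.

For part 2 we use three facts about fields of degree $n\in\{3,4,5\}$ with absolute discriminant at most $X$.

* There are $\asymp X$ of them [DH, Bh1].
* Only $o(X)$ are primitive with Galois group other than $S_n$ [DH, Wo, Bh1].
* Among the $S_n$-fields, those whose discriminant is divisible by some $p^2$ with $p>M$ have upper density tending to 0 as $M\to\infty$ [Bh2].

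With Proposition 7, these show that only $o(X)$ primitive fields carry a new point. This completes the cases $n=3$ and $n=5$.

An imprimitive quartic field $K$ contains a quadratic field $F$. A new point over $K$ lies in $C(K)\setminus C(F)$. For fixed $F$, part 1 shows that this happens for $o(X)$ fields $K$. Uniformly in $F$, there are $O(X|\Delta_F|^{-3/2})$ quadratic extensions $K/F$ with $|\Delta_K|\le X$. This follows from $|\Delta_K|=\Delta_F^2\,|\operatorname{disc}(K/F)|$ and genus theory; see [CDO]. So the fields with $|\Delta_F|>M$ contribute $O(XM^{-1/2})$. Letting $M\to\infty$ completes the case $n=4$. ∎
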